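\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage{algorithm,algpseudocode,enumitem,mathpazo,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}

\title{Determinant Maximization Beyond Matroids:\\
Matchings, Matroid Parity and Matrices of Bounded Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Determinant maximization asks for a feasible set of vectors in $\R^d$ of largest volume. Under a matroid constraint, deciding whether the optimum is nonzero is matroid intersection, and $e^{O(d)}$-approximation algorithms have recently been found. We give a randomized $e^{O(d)}$-approximation in the non-bipartite setting, where the vectors sit on the vertices of a graph and one selects the vertices of a matching of a given size. Deciding whether the optimum is nonzero now includes linear matroid parity, and the natural convex relaxation has unbounded gap. Our factor matches the known hardness up to the constant in the exponent.

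The method needs no combinatorial structure. Given arbitrary real $d\times d$ matrices of rank at most $\rho$, with no assumption of symmetry or positivity, it maximizes $|\det|$ over their convex hull within a factor $O(\rho^6)^d$. We also show that a factor $(\log\rho)^{\Omega(d)}$ is NP-hard to achieve. The algorithm repeatedly solves a random linear system and reweights the input by leverage scores. Its analysis rests on a comparison inequality for negative moments of Gaussian determinants, which takes the place of convexity.
\end{abstract}

\section{Introduction}

An instance of determinant maximization consists of vectors $v_1,\dots,v_n\in\R^d$ and a family of feasible subsets of $[n]$. One seeks a feasible $S$ for which $\det(\sum_{a\in S}v_av_a^\top)$ is largest. If the feasible sets are the bases of a matroid, then testing whether the optimum is nonzero is a matroid intersection problem. Brown, Laddha, Pittu, Singh and Tetali~\cite{BLPST22} and Brown, Laddha, Pittu and Singh~\cite{BLPS22} made the exchange graph algorithm for that problem quantitative and obtained a $d^{O(d)}$-approximation. The factor has since been reduced to $e^{O(d)}$~\cite{SV26,BX26,BLSX26}.

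These results raise a general question. \emph{When we can efficiently find a nonzero feasible determinant, can we also find a nearly largest one?} The classical tractable problem past the intersection of linear matroids is linear matroid parity~\cite{Lov80}, which contains matching in general graphs. Both are special cases of testing whether a symbolic determinant $\det(\sum_i g_iA_i)$ vanishes, which can be done by random substitution~\cite{Lov79}. We answer the question positively for linear matroid parity, and for all symbolic determinants whose matrices have bounded rank.

In \emph{determinant maximization under a matching constraint} we are given the vectors, a graph $G=([n],E)$ and an integer $r\ge1$. An $r$-matching is a matching with $r$ edges, and we assume that one exists. For an $r$-matching $M$, let $V_M$ be the $d\times 2r$ matrix of the vectors on the covered vertices. We wish to maximize
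\[
\val(M)=\begin{cases}\det(V_M^\top V_M)&\text{if }2r\le d,\\[2pt]
\det(V_MV_M^\top)&\text{if }2r\ge d.\end{cases}
\]
If $G$ consists of disjoint edges and $2r=d$, then deciding whether the optimum is nonzero is exactly linear matroid parity. Here are three problems of this form.

\paragraph{Experimental design with two responses.} Suppose that each experiment yields two linear measurements of an unknown parameter in $\R^d$, so that its information matrix is $v_av_a^\top+v_bv_b^\top$. Choosing $r$ experiments under the $D$-optimality criterion is the problem above on a graph of disjoint edges. With three measurements per experiment, every finite approximation factor is NP-hard, since coordinate vectors encode exact cover by $3$-sets.

\paragraph{Network design with paired links.} Suppose that links are sold in pairs, as when one cable visits three sites. By the matrix-tree theorem, buying $r$ pairs so as to maximize the number of spanning trees is a design problem with two responses.

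\paragraph{Diversity under two kernels.} Suppose that item $i$ has two feature vectors $a_i$ and $b_i$. Representing it by the pair $(a_i,0),(0,b_i)$ makes the objective a product of two Gram determinants. If $b_i$ is the coordinate vector of the group containing $i$, we recover the partition constraint that allows one item per group.

\subsection{Our Results and Contributions}

All inputs are rational. Our algorithms run in polynomial time in the bit model, and their success probability can be amplified by repetition.

\begin{theorem}\label{thm:matching}
There is a randomized polynomial time algorithm for determinant maximization under a matching constraint that, with probability at least $1/2$, returns an $r$-matching $M$ with
\[
\val(M)\ \ge\ e^{-O(\min\{r,d\})}\cdot\max_{M^*}\val(M^*).
\]
The approximation factor is never more than $9^{2r}$. In particular, it is at most $9^d$ when $2r=d$.
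\end{theorem}

When $G$ is complete and $2r=d$, this is the largest subdeterminant problem, which is NP-hard to approximate within $c^d$ for some $c>1$~\cite{DEFM15}. So the exponent has the right order. To our knowledge, no $e^{O(d)}$ guarantee was previously known for general $G$, even for estimating the optimal value.

The same method applies to matrices with no combinatorial meaning.

\begin{theorem}\label{thm:hull}
There is a randomized polynomial time algorithm that, given $A_1,\dots,A_m\in\R^{d\times d}$ of rank at most $\rho$, returns with probability at least $1/2$ a convex combination $A$ of them with
\[
|\det A|\ \ge\ (C\rho^6)^{-d}\cdot\max\big\{|\det A^*| : A^*\in\operatorname{conv}(A_1,\dots,A_m)\big\}.
\]
It also estimates the largest absolute value of a coefficient of $\det(\sum_i g_iA_i)$ within a factor $(C\rho^6)^d$. Here $C$ is an absolute constant.
\end{theorem}

For positive semidefinite matrices this maximization is a convex problem. In general it is not, and the dependence on the rank cannot be removed.

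\begin{theorem}\label{thm:hard}
There is $c>0$ such that, for every sufficiently large constant $\rho$, the maximum in Theorem~\ref{thm:hull} is NP-hard to approximate within $(\log\rho)^{cd}$.
\end{theorem}

The analysis also shows that two properties of real stable polynomials survive for matroid parity, up to a constant factor per dimension. They are log-concavity and a van der Waerden type inequality. Write $x^M=\prod_{i\in M}x_i$.

\begin{corollary}\label{cor:structure}
Let $2r=d$, and suppose that $Z(x)=\sum_M\val(M)\,x^M$ is not identically zero.
\begin{enumerate}[label=(\alph*)]
\item There is a concave function $H$ on $\R^E_{>0}$ with $Z^{1/r}\le H\le 8\pi e\,Z^{1/r}$.
\item If $\nu$ is a distribution on $r$-matchings of positive value, with edge marginals $\alpha_i$, then
\[
Z(\one)\ \ge\ (8\pi)^{-r}\exp\big(\E_{M\sim\nu}\log\val(M)\big)\prod_{i\in E}\alpha_i^{-\alpha_i}.
\]
\end{enumerate}
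\end{corollary}

For example, take coordinate vectors and a $\Delta$-regular graph in which every odd vertex set is left by at least $\Delta$ edges. By Edmonds' theorem~\cite{Edm65} we may take all $\alpha_i=1/\Delta$, so the graph has at least $(\Delta/8\pi)^{n/2}$ perfect matchings. We give this special case as an illustration and claim no priority for it.

\paragraph{Technical Overview.} The new obstacle is parity, and it can be hidden in the vectors. Let $d=6$ and $r=3$, and let $G$ have six disjoint edges carrying the pairs $(e_1,e_2)$, $(e_2,e_3)$, $(e_3,e_1)$, $(e_4,e_5)$, $(e_5,e_6)$, $(e_6,e_4)$. Weight $1/2$ on every edge is a convex combination of feasible solutions, and its information matrix is the identity. Yet the optimum is zero. In general such odd subspaces can be nested and only approximately present, so it is unclear what a blossom algorithm should shrink.

Random substitution sees all these obstacles without locating them. Given $A_1,\dots,A_m\in\CC^{\ell\times\ell}$, put
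\[
A(g)=\sum_{i=1}^m g_iA_i,\qquad P(g)=\det A(g).
\]
For $x\in\R^m_{>0}$, let $\E_x$ denote expectation when the $g_i$ are independent complex Gaussians with variances $x_i$. We use $\E_x\log|P(g)|$, subject to $\sum_ix_i\le\ell$, as a relaxation. Two difficulties remain: this function is not concave, and we need to round it.

The gradient is a poor guide, because an improvement may need every edge of a long alternating cycle. We replace it by a vector of random \emph{prices}. Draw $g$ and an independent standard complex Gaussian $z\in\CC^\ell$, and set
\begin{equation}\label{eq:prices}
w=A(g)^{-1}z,\qquad u_i=A_iw,\qquad L_x(w)=I+\sum_i x_iu_iu_i^*,\qquad p_i=u_i^*L_x(w)^{-1}u_i .
\end{equation}
The numbers $x_ip_i$ are ridge leverage scores, so they sum to at most $\ell$. For intuition, let $A(g)$ be the Tutte matrix of a graph. After a diagonal scaling, $L_x(w)$ is a grounded Laplacian in which the edge $i=\{a,b\}$ has conductance $x_i|w_aw_b|^2$. Its clusters of high conductance play the role of blossoms, much as the level sets of Seb\H{o}'s potentials do~\cite{Seb90}.

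Our main lemma says that these individual prices control the effect of raising any number of variances at once.

\begin{restatable}[Comparison]{lemma}{comparison}\label{lem:comparison}
Let $A_1,\dots,A_m\in\CC^{\ell\times\ell}$ be any matrices with $P\not\equiv0$. For all $x\in\R^m_{>0}$, $y\in\R^m_{\ge0}$ and $0<s<2$,
\[
-\frac1s\log\E_{x+y}|P(g)|^{-s}\ \le\ \E_x\log|P(g)|+\frac1s\sum_{i=1}^m\E_x\log(1+y_ip_i).
\]
\end{restatable}

The proof changes variables from $z$ to $w$. For fixed $w$ the vector $A(g)w$ is linear in $g$, so the resulting weight on $g$ is a Gaussian density times $|P(g)|^2$. The Jacobian $|P(g)|^2$ turns a negative moment into a positive one, and positive moments increase with the covariance.

We apply the lemma with $y$ supported on an optimal solution. Anti-concentration bounds the left side from below in terms of the optimum. Hence, while $x$ is poor, the elements of the optimal solution have high prices on average. Averaging $x$ with the leverage scores then increases the product of their weights geometrically, which cannot continue for more than $O(\log m)$ rounds.

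To round, we draw $g$ once more and eliminate its coordinates one at a time. Each discrete choice is made with probability proportional to a weighted squared determinant. An identity along the path of choices bounds the loss of the whole pass (Lemma~\ref{lem:round}).

\subsection{Related Work}

\paragraph{Determinant Maximization Under Matroid Constraints.} Nikolov~\cite{Nik15} obtained a single-exponential approximation for a cardinality constraint. For matroids of rank at most $d$, single-exponential estimates of the optimum came from stable and log-concave polynomials~\cite{NS16,AOV18}. Madan et al.~\cite{MNST20} treated larger ranks. After the $d^{O(d)}$-approximations of~\cite{BLPST22,BLPS22}, single-exponential approximations were given for partition matroids by Sun and Vondr\'ak~\cite{SV26} and by Bansal and Xu~\cite{BX26}, and for all matroids by Bansal, Li, Singh and Xu~\cite{BLSX26}. The last paper also notes that the approximate counting algorithm of Chen and Liu~\cite{CL26} gives a randomized $e^{2d+o(d)}$-approximation. These results concern two matroids and do not cover matchings in general graphs. Conversely, Theorem~\ref{thm:matching} does not cover matroids given by an oracle, for which parity needs exponentially many queries~\cite{JK82}.

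\paragraph{Matroid Parity and Symbolic Determinants.} Iwata and Kobayashi~\cite{IK22} solved linear matroid parity with additive weights. The logarithm of a determinant is not additive, so their algorithm does not apply here. Operator scaling~\cite{GGOW20} gives a quantitative theory of symbolic matrices in non-commuting variables. For matroid parity it captures the fractional relaxation~\cite{OS23}, and so it misses the obstruction in the example above.

\paragraph{Sources of the Techniques.} Gaussian determinants were used as single-exponential estimators by Barvinok~\cite{Bar99}. Anti-concentration was brought to determinant maximization by Ebrahimi, Straszak and Vishnoi~\cite{ESV17}, and is also used in~\cite{SV26}. The change of variables in Lemma~\ref{lem:comparison} is of the kind behind the Kac--Rice formula. Reweighting by leverage scores is classical in optimal design~\cite{STT78}, and our telescoping analysis follows Cohen, Cousins, Lee and Yang~\cite{CCLY19}. The rounding adapts the gate-by-gate sampler of Bravyi, Gosset and Liu~\cite{BGL22}. Their sampler starts from an exact sample of a squared-amplitude distribution, whereas ours starts from a plain Gaussian.

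\subsection{Organization}
Section~\ref{sec:prelim} sets up the tools and states the algorithm. Section~\ref{sec:prices} proves Lemma~\ref{lem:comparison} and analyzes the reweighting. Section~\ref{sec:round} analyzes the rounding and proves Theorem~\ref{thm:matching}. Section~\ref{sec:rank} proves Theorems~\ref{thm:hull} and~\ref{thm:hard}. Appendix~\ref{app:omitted} proves Corollary~\ref{cor:structure} and a univariate estimate. The main text assumes exact Gaussian samples, and Appendix~\ref{app:bits} removes this assumption.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, $u^*$ is the conjugate transpose of $u$, and $\one_S$ is the indicator vector of $S$. The letter $\ell$ is the size of the matrices $A_i$. It equals $2r$ for Theorem~\ref{thm:matching} and $d$ for Theorem~\ref{thm:hull}.

\subsection{Complex Gaussians}
For $\Sigma\succ0$, the distribution $\cN(\Sigma)$ on $\CC^m$ has density
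\[
\varphi_\Sigma(g)=\pi^{-m}(\det\Sigma)^{-1}\exp(-g^*\Sigma^{-1}g).
\]
We abbreviate $\cN(\diag x)$ to $\cN(x)$. A nonzero polynomial in Gaussian variables is almost surely nonzero, and the logarithm of its modulus is integrable.

\begin{fact}\label{fact:gauss}
Let $g\sim\cN(\xi)$ be a scalar, and let $q(g)=\sum_jq_jg^j$ be a polynomial.
\begin{enumerate}[label=(\alph*)]
\item $\E|q(g)|^2=\sum_j j!\,\xi^j|q_j|^2$.
\item $\E|g-\zeta|^{-1}\le\E|g|^{-1}=\sqrt{\pi/\xi}$ for every $\zeta\in\CC$.
\end{enumerate}
\end{fact}
The equalities hold because $|g|^2/\xi$ is a standard exponential variable and the phase of $g$ is uniform and independent of it. The inequality holds because, among discs of a given radius, the centered one has the largest Gaussian measure.

\begin{lemma}\label{lem:monotone}
If $\Sigma'\succeq\Sigma\succ0$, $P$ is a polynomial on $\CC^m$ and $t>0$, then $\E_{\cN(\Sigma')}|P|^t\ge\E_{\cN(\Sigma)}|P|^t$.
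\end{lemma}
\begin{proof}
Write a sample of $\cN(\Sigma')$ as $g+h$, where $g\sim\cN(\Sigma)$ and $h$ is an independent complex Gaussian with covariance $\Sigma'-\Sigma$. Multiplying $h$ by a uniform phase does not change its law. The function $\zeta\mapsto|P(g+\zeta h)|^t$ is subharmonic, so its average over the unit circle is at least $|P(g)|^t$.
\end{proof}

\subsection{The Pfaffian of an Instance}\label{sec:pfaffian}
Number the edges of $G$ by $1,\dots,m$. We first map the vectors at random into $\CC^{2r}$.

\begin{definition}[Random embedding]
If $2r<d$, put $h=2r$ and $\hat v_a=\Gamma v_a$, where $\Gamma\in\CC^{2r\times d}$ has independent $\cN(1)$ entries. If $2r\ge d$, put $h=2r-d$ and obtain each $\hat v_a$ by appending $h$ fresh independent $\cN(1)$ coordinates to $v_a$.
\end{definition}

For an edge $i=\{a,b\}$ with $a<b$, let $A_i=\hat v_a\hat v_b^\top-\hat v_b\hat v_a^\top$. Then $A(g)$ is skew-symmetric, and $P=Q^2$ with $Q(g)=\Pf A(g)$. Expanding the $r$-th exterior power of $\sum_i g_i\,\hat v_a\wedge\hat v_b$ gives Lov\'asz's formula~\cite{Lov79}
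\begin{equation}\label{eq:pf}
Q(g)=\sum_{M\text{ an $r$-matching}}c_M\,g^M,\qquad c_M=\det\hat V_M .
\end{equation}
Here the columns of $\hat V_M$ are listed edge by edge. Edge sets that are not matchings repeat a column and contribute nothing.

\begin{lemma}\label{lem:embed}
For every $r$-matching $M$ we have $\E|c_M|^2=h!\val(M)$. If $\val(M)>0$, then
\[
\E\log|c_M|^2\ \ge\ \log\big(h!\val(M)\big)-\log\big(2\sqrt{2r}\big).
\]
\end{lemma}
\begin{proof}
We claim that $|c_M|^2$ has the law of $\val(M)\chi_1\cdots\chi_h$, where the $\chi_j$ are independent Gamma variables of shape $j$ and mean $j$. If $2r\ge d$, apply Gram--Schmidt to the rows of $\hat V_M$. The first $d$ rows contribute $\val(M)$. If this is nonzero, the remaining rows are projected onto subspaces of dimensions $h,\dots,1$. If $2r<d$, write $V_M=OR$, where $O$ has orthonormal columns and $\det(R)^2=\val(M)$. Then apply the same argument to the standard Gaussian matrix $\Gamma O$.

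This gives the first assertion. For the second, the digamma function satisfies $\E\log\chi_j=\psi(j)\ge\log(j-\frac12)$, and
\[
\prod_{j=1}^{h}\frac{j}{j-1/2}\le\prod_{j=1}^{2r}\frac{j}{j-1/2}=4^{2r}\Big/\binom{4r}{2r}\le2\sqrt{2r}.\qedhere
\]
\end{proof}

\subsection{Algorithm}
The algorithm has two phases. The first computes variances. For a matching instance, it draws a fresh embedding in every round. For Theorem~\ref{thm:hull}, the matrices are the same in all rounds.

\begin{algorithm}[H]
\caption{Reweighting, with step $\beta\in(0,1]$ and $T$ rounds}\label{alg:weights}
\begin{algorithmic}
\State $x^0\gets(1/m,\dots,1/m)$
\For{$t=0,\dots,T-1$}
\State Draw $g\sim\cN(x^t)$ and $z\sim\cN(I_\ell)$, and compute the prices $p^t$ from~\eqref{eq:prices}
\State $x_i^{t+1}\gets x_i^t\,\dfrac{1+\beta p_i^t}{1+\beta}$, rounded down to a multiple of $\dfrac{4^{-T}}{mT}$, for each $i$
\EndFor
\State Return $x^t$ for a uniformly random $t\in\{0,\dots,T-1\}$
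\end{algorithmic}
\end{algorithm}

The second phase replaces each Gaussian variable by one of finitely many options.

\begin{definition}[Menu]
A menu for degree $\rho$ and variance $\xi$ is a list of linear functionals $\phi_0,\dots,\phi_R$ on the univariate polynomials of degree at most $\rho$, with positive weights $\lambda(0),\dots,\lambda(R)$, such that every such polynomial $q$ satisfies
\begin{equation}\label{eq:menu}
\E_{g\sim\cN(\xi)}|q(g)|^2\ \le\ \sum_{j=0}^R\lambda(j)\,|\phi_j(q)|^2 .
\end{equation}
\end{definition}

For degree one we use the \emph{coefficient menu}. It has $\phi_0(q)=q(0)$ with weight $1$, and $\phi_1(q)=q'(0)$ with weight $\xi$. It satisfies~\eqref{eq:menu} by Fact~\ref{fact:gauss}(a). For the polynomial~\eqref{eq:pf}, the two options are to discard an edge and to select it.

Let $Q$ be a nonzero polynomial of degree at most $\rho$ in each variable. Suppose that variable $i$ has a menu for variance $x_i$, with weights $\lambda_i$. In step $i$ below, $\phi_j$ acts on the $i$-th variable and leaves a polynomial in the later ones.

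\begin{algorithm}[H]
\caption{Rounding $Q$ at variances $x$}\label{alg:round}
\begin{algorithmic}
\State Draw $g\sim\cN(x)$ and set $Q_0\gets Q$
\For{$i=1,\dots,m$}
\State Choose $j_i=j$ with probability proportional to $\lambda_i(j)\,\big|(\phi_jQ_{i-1})(g_{i+1},\dots,g_m)\big|^2$
\State $Q_i\gets\phi_{j_i}Q_{i-1}$
\EndFor
\State Return $J=(j_1,\dots,j_m)$
\end{algorithmic}
\end{algorithm}

Write $Q[J]$ for the final constant $Q_m$, and put $\lambda(J)=\prod_i\lambda_i(j_i)$. If $Q_{i-1}(g_i,\dots,g_m)\ne0$, then~\eqref{eq:menu} shows that some option in step $i$ has positive weight. The chosen option has $Q_i(g_{i+1},\dots,g_m)\neq0$. So the procedure is almost surely well defined, and $Q[J]\ne0$. In either phase, a run is abandoned if the sampled $g$ is a zero of the polynomial.

The polynomials $Q_i$ are never written out. With the coefficient menu, let $S\subseteq[i]$ be the set selected so far. Then $Q_i(g_{i+1},\dots,g_m)$ is the coefficient of $\tau^{|S|}$ in $Q(\tau\one_S+(0,\dots,0,g_{i+1},\dots,g_m))$, which we find by interpolation.

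\section{Prices Certify a Large Determinant}\label{sec:prices}

We first prove the comparison inequality. We then show that Algorithm~\ref{alg:weights} keeps every price low on average, and that low prices bound the coefficients of the Pfaffian.

\comparison*
\begin{proof}
For $w\in\CC^\ell$, let $U=U(w)$ be the $\ell\times m$ matrix with columns $A_iw$. Then $A(g)w=Ug$ and $L_x(w)=I+U\diag(x)U^*$. Define
\[
\Sigma_x(w)=\big(\diag(x)^{-1}+U^*U\big)^{-1}.
\]
The identity $\det(I+BC)=\det(I+CB)$ gives $\det\Sigma_x(w)=\big(\prod_ix_i\big)/\det L_x(w)$.

Given $g$ with $P(g)\neq0$, the vector $w=A(g)^{-1}z$ has density $\pi^{-\ell}|P(g)|^2e^{-\|A(g)w\|^2}$. So the joint density of $(g,w)$ is
\[
\pi^{-\ell}\,|P(g)|^2\,e^{-\|Ug\|^2}\varphi_{\diag x}(g)
=\pi^{-\ell}\,\frac{|P(g)|^2\,\varphi_{\Sigma_x(w)}(g)}{\det L_x(w)} .
\]
Put $K_x(w)=\E_{g\sim\cN(\Sigma_x(w))}|P(g)|^{2-s}$. By Tonelli's theorem, every measurable $f\ge0$ satisfies
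\begin{equation}\label{eq:identity}
\E_x\big[|P(g)|^{-s}f(w)\big]=\pi^{-\ell}\int_{\CC^\ell}f(w)\,\frac{K_x(w)}{\det L_x(w)}\,dw .
\end{equation}
Since $y\ge0$, we have $\Sigma_{x+y}(w)\succeq\Sigma_x(w)$. Lemma~\ref{lem:monotone} therefore gives $K_{x+y}(w)\ge K_x(w)$. Applying~\eqref{eq:identity} first at $x+y$ and then at $x$,
\begin{equation}\label{eq:compare}
\E_{x+y}|P(g)|^{-s}
\ \ge\ \pi^{-\ell}\int_{\CC^\ell}\frac{K_x(w)}{\det L_{x+y}(w)}\,dw
\ =\ \E_x\left[|P(g)|^{-s}\,\frac{\det L_x(w)}{\det L_{x+y}(w)}\right].
\end{equation}
With $Y=\diag(y)$, Hadamard's inequality gives
\[
\frac{\det L_{x+y}(w)}{\det L_x(w)}=\det\big(I+Y^{1/2}U^*L_x(w)^{-1}UY^{1/2}\big)\le\prod_i(1+y_ip_i).
\]
Substitute this in~\eqref{eq:compare} and apply Jensen's inequality to obtain
\[
\log\E_{x+y}|P(g)|^{-s}\ \ge\ -s\,\E_x\log|P(g)|-\sum_i\E_x\log(1+y_ip_i).
\]
The right side is finite, because $L_x(w)\succeq x_iu_iu_i^*$ implies $0\le p_i\le1/x_i$. Dividing by $-s$ completes the proof.
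\end{proof}

\begin{lemma}\label{lem:regret}
In every completed run of Algorithm~\ref{alg:weights}, all iterates satisfy $0<x_i^t\le1$ and $\sum_ix_i^t\le\ell$. Moreover, for every $i$,
\[
\frac1T\sum_{t=0}^{T-1}\log(1+\beta p_i^t)\ \le\ \log(1+\beta)+\frac{\log(em)}{T}.
\]
\end{lemma}
\begin{proof}
We have $0\le x_ip_i\le1$ and $\sum_ix_ip_i=\ell-\operatorname{tr}L_x(w)^{-1}\le\ell$. Before rounding, the new iterate is a convex combination of $x$ and $(x_ip_i)_i$. This proves the two upper bounds.

If $x_i^t\ge4^{-t}/m$, then the new value before rounding is at least $4^{-t}/(2m)\ge2\cdot4^{-T}/m$. So rounding multiplies it by at least $1-\frac1{2T}\ge\max\{\frac12,e^{-1/T}\}$. By induction, $x_i^t\ge4^{-t}/m$ for all $t$. Multiplying the updates gives
\[
1\ \ge\ x_i^T\ \ge\ \frac1{em}\prod_{t=0}^{T-1}\frac{1+\beta p_i^t}{1+\beta}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:certificate}
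Fix the embedding, and let $M$ be an $r$-matching with $c_M\ne0$. For every $x\in\R^m_{>0}$ and all positive numbers $(y_i)_{i\in M}$,
\[
\log|c_M|^2\ \le\ \E_x\log|Q(g)|^2+r\log\pi+\sum_{i\in M}\big(2\,\E_x\log(1+y_ip_i)-\log y_i\big).
\]
\end{lemma}
\begin{proof}
Put $y_i=0$ for $i\notin M$, and let $g\sim\cN(x+y)$. The polynomial $Q$ is affine in each variable. For $i\in M$, Fact~\ref{fact:gauss}(b) shows that the expectation of $|Q|^{-1}$ over $g_i$ alone is at most $\sqrt{\pi/y_i}\,|\partial_iQ|^{-1}$. Repeat this with $\partial_iQ$ and the next edge of $M$. After $r$ steps the derivative is the constant $c_M$. Hence
\[
\E_{x+y}|P|^{-1/2}=\E_{x+y}|Q|^{-1}\le|c_M|^{-1}\prod_{i\in M}\sqrt{\pi/y_i}.
\]
Now apply Lemma~\ref{lem:comparison} with $s=1/2$.
\end{proof}

\section{A Large Determinant Gives a Good Matching}\label{sec:round}

The choices of Algorithm~\ref{alg:round} depend on coordinates of $g$ that have not yet been eliminated. Those coordinates are therefore not Gaussian given the past. We avoid this issue by fixing the whole sequence of choices and then integrating over $g$.

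\begin{lemma}\label{lem:round}
For every sequence $J$, Algorithm~\ref{alg:round} satisfies
\[
\E\big[\,|Q(g)|^2\cdot\one\{\text{the output is }J\}\,\big]\ \le\ \lambda(J)\,|Q[J]|^2 .
\]
\end{lemma}
\begin{proof}
Fixing $J$ fixes the polynomials $Q_0,\dots,Q_m$. Define
\[
a_i=|Q_i(g_{i+1},\dots,g_m)|^2,\qquad
W_i=\sum_j\lambda_i(j)\,\big|(\phi_jQ_{i-1})(g_{i+1},\dots,g_m)\big|^2,
\]
and read a fraction with denominator zero as zero. Given $g$, the output is $J$ with probability $\prod_{i=1}^m\lambda_i(j_i)a_i/W_i$. Since $a_0=|Q(g)|^2$ and $a_m=|Q[J]|^2$, the left side of the lemma equals
\[
\lambda(J)\,|Q[J]|^2\cdot\E_x\prod_{i=1}^m\frac{a_{i-1}}{W_i}.
\]
The $i$-th factor depends only on $g_i,\dots,g_m$, and its denominator does not depend on $g_i$. By~\eqref{eq:menu}, its expectation over $g_i$ is at most one. Integrating over $g_1,g_2,\dots,g_m$ in that order bounds the last expectation by one.
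\end{proof}

When $r>d$, there are enough edges to cover any $d$ coverable vertices separately, and the problem reduces to one with a matroid constraint. We use the following result for that range only.

\begin{theorem}[{\cite[Corollary 1.2]{BLSX26}}]\label{thm:blsx}
Given $v_1,\dots,v_n\in\R^d$ and a matroid on $[n]$ of rank at least $d$, one can find in polynomial time a basis $W$ for which $\det(\sum_{a\in W}v_av_a^\top)$ is at least $e^{-14d-1}$ times its maximum over all bases.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
We keep an arbitrary $r$-matching as a fallback, so we may assume that an optimal matching $M^*$ has value $\OPT>0$. Run Algorithm~\ref{alg:weights} with $\beta=1$ and $T=\lceil100\log(em)\rceil$, and let $x$ be its output. Draw a fresh embedding, and run Algorithm~\ref{alg:round} on~\eqref{eq:pf} with the coefficient menus. Its output indexes a nonzero coefficient, so it is the indicator vector of an $r$-matching $M$ with $\val(M)>0$.

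Let $F(x)$ be the expectation of $\log|Q(g)|^2$ over the embedding and over $g\sim\cN(x)$. The embedding in round $t$ is independent of $x^t$. Apply Lemma~\ref{lem:certificate} in that round to $M^*$, with all $y_i=1$. Take expectations and average over $t$. By Lemmas~\ref{lem:embed} and~\ref{lem:regret},
\begin{equation}\label{eq:relax}
\log(h!\,\OPT)-\log(2\sqrt{2r})\ \le\ \E F(x)+r\log(4\pi)+0.02\,r .
\end{equation}

Now fix $x$. Divide the inequality of Lemma~\ref{lem:round} by the value of the corresponding matching, sum over matchings, and average over the embedding. By Lemma~\ref{lem:embed} and the bound $\sum_ix_i\le2r$,
\[
\E\,\frac{|Q(g)|^2}{\val(M)}
\ \le\sum_{M':\,\val(M')>0}x^{M'}\,\frac{\E|c_{M'}|^2}{\val(M')}
\ \le\ h!\,\frac{(2r)^r}{r!}
\ \le\ h!\,\frac{(2e)^r}{\sqrt{2\pi r}} .
\]
By Jensen's inequality, $F(x)-\E\log\val(M)$ is at most the logarithm of the right side. Averaging over $x$ and using~\eqref{eq:relax},
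\[
\E\log\frac{\OPT}{\val(M)}\ \le\ r\log(8\pi e)+\log\frac2{\sqrt\pi}+0.02\,r\ \le\ 4.37\,r .
\]
The random variable on the left is nonnegative, and $\log81>4.39$. By Markov's inequality, $\val(M)\ge81^{-r}\,\OPT$ with probability at least $1/250$. The best of a constant number of runs is therefore a $9^{2r}$-approximation with probability at least $1/2$. This proves the theorem when $r\le d$.

Suppose that $r>d$. The vertex sets that can be covered by a matching are the independent sets of a matroid, and independence can be tested in polynomial time~\cite{EF65}. Truncate this matroid to rank $r$. A uniformly random set of $r$ vertices covered by $M^*$ is a basis. By the Cauchy--Binet formula, its expected determinant is
\[
\OPT\cdot\prod_{j=0}^{d-1}\frac{r-j}{2r-j}\ \ge\ \OPT\Big/\binom{2d}{d}\ \ge\ 4^{-d}\,\OPT .
\]
Theorem~\ref{thm:blsx} thus gives a basis $W$ with determinant at least $4^{-d}e^{-14d-1}\OPT$. Cover $W$ by a matching with at most $r$ edges, and enlarge it to an $r$-matching along augmenting paths. No vertex becomes uncovered, so the determinant does not decrease. Return the better of this matching and the one found above.
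\end{proof}

\section{Matrices of Bounded Rank}\label{sec:rank}

Lemmas~\ref{lem:comparison}, \ref{lem:regret} and~\ref{lem:round} hold for arbitrary matrices. To prove Theorem~\ref{thm:hull}, we need an anti-concentration bound and a menu for degree $\rho$. The first is proved in Appendix~\ref{app:omitted}.

\begin{restatable}{lemma}{univariate}\label{lem:univariate}
Let $q(g)=\sum_jq_jg^j$ have degree at most $\rho$, let $g\sim\cN(\xi)$, and let $s=1/(2\rho^2)$. For every $j\ge1$,
\[
\big(\E|q(g)|^{-s}\big)^{-1/s}\ \ge\ \big(\sqrt\xi/(5\rho)\big)^j\,|q_j| .
\]
\end{restatable}

\begin{lemma}\label{lem:evalmenu}
Let $R=4\rho^2$ and $0<\xi\le1$. The evaluations $\phi_j(q)=q(j)$ for $j=0,\dots,R$, with weights $\lambda(0)=1$ and $\lambda(j)=2\xi$ for $j\ge1$, form a menu for degree $\rho$ and variance $\xi$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ be the maximum modulus on $[0,R]$. Markov's inequality for polynomials of degree at most $\rho$ states that $\|q'\|\le(2\rho^2/R)\|q\|=\|q\|/2$. Hence $|q^{(j)}(0)|\le2^{-j}\|q\|$. Every point of $[0,R]$ is within distance one of $\{1,\dots,R\}$, so also $\max_{1\le j\le R}|q(j)|\ge\|q\|/2$. By Fact~\ref{fact:gauss}(a),
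\[
\E|q(g)|^2\le|q(0)|^2+\xi\sum_{j\ge1}4^{-j}\|q\|^2\le|q(0)|^2+\frac{4\xi}3\sum_{j=1}^R|q(j)|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
We may assume that $1\le\rho\le d$ and $P\not\equiv0$. The polynomial $P(g)=\sum_\mu c_\mu g^\mu$ is homogeneous of degree $d$ and has degree at most $\rho$ in each variable. This is the only way in which we use the ranks. Let $c=\max_\mu|c_\mu|$. Every monomial of $P$ has $\mu!:=\prod_i\mu_i!\le\rho^d$. So every probability vector $\theta$ satisfies
\begin{equation}\label{eq:benchmark}
|P(\theta)|\ \le\ c\rho^d\sum_{|\mu|=d}\frac{\theta^\mu}{\mu!}\ =\ \frac{c\rho^d}{d!}\ \le\ B:=c\,(e\rho/d)^d .
\end{equation}

Put $s=1/(2\rho^2)$. Run Algorithm~\ref{alg:weights} with $\beta=s$ and $T=\lceil\log(em)/s\rceil$, and let $x$ be its output. Let $\bar F$ be the expectation of $\E_x\log|P(g)|$ over this run.

Choose $\mu$ with $|c_\mu|=c$. Let $S$ be its support, so that $|S|\le d$, and put $y=s\one_S$. Apply Lemma~\ref{lem:univariate} to the variables of $S$ in turn, each time passing to the coefficient of $g_i^{\mu_i}$. By homogeneity, the last coefficient is the constant $c_\mu$. Thus, for every $t$,
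\[
\big(\E_{x^t+y}|P|^{-s}\big)^{-1/s}\ \ge\ c\,\big(\sqrt s/(5\rho)\big)^d\ \ge\ c\,(8\rho^2)^{-d}.
\]
Lemmas~\ref{lem:comparison} and~\ref{lem:regret} now give
\begin{equation}\label{eq:relax2}
\log c-d\log(8\rho^2)\ \le\ \bar F+\frac ds\Big(\log(1+s)+\frac{\log(em)}T\Big)\ \le\ \bar F+2d .
\end{equation}

Run Algorithm~\ref{alg:round} on $P$ at variances $x/R$, with the menus of Lemma~\ref{lem:evalmenu}. Every step only evaluates $P$. The output $J\in\{0,\dots,R\}^m$ has $P(J)\ne0$, and we return $A(\theta)$ for $\theta=J/\|J\|_1$. If $J$ has $\sigma(J)$ nonzero entries, then $\|J\|_1^{2d}\le R^{2d}\sigma(J)^{2d}\le(Rd)^{2d}e^{\sigma(J)}$. For fixed $x$, Lemma~\ref{lem:round} gives
\[
\E\,\frac{|P(g)|^2}{|P(\theta)|^2}\ \le\ \sum_J\lambda(J)\,\|J\|_1^{2d}
\ \le\ (Rd)^{2d}\prod_i(1+2ex_i)\ \le\ (Rd)^{2d}\exp(2ed).
\]
Dividing the variances by $R$ lowers $\E\log|P(g)|$ by $\frac d2\log R$. By Jensen's inequality,
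\[
\E\log|P(\theta)|\ \ge\ \bar F-\tfrac32d\log R-d\log d-ed .
\]
Together with~\eqref{eq:relax2}, this yields
\[
\E\log\frac{B}{|P(\theta)|}\ \le\ d\,(6\log\rho+3+e+\log64)\ \le\ d\,(6\log\rho+10).
\]
The variable on the left is nonnegative by~\eqref{eq:benchmark}. So with probability at least $1/(6\log\rho+11)$ we have $|P(\theta)|\ge(e^{11}\rho^6)^{-d}B$. Take the best of $O(\log(2\rho))$ runs. By~\eqref{eq:benchmark}, this approximates both the optimum and $B$, and hence also $c$.
\end{proof}

For the lower bound we use the classical fact that a power of a quadratic form is the determinant of a Clifford multiplication.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
A Label Cover instance has a bipartite graph with edge set $\mathcal E$, a left label set, a right label set $[q]$, and a map $\pi_{uv}$ from left labels to $[q]$ for each edge $uv$. A labeling satisfies $uv$ if $\pi_{uv}$ sends the label of $u$ to the label of $v$. There is $c_0>0$ such that, for every integer $t\geq1$, it is NP-hard to distinguish satisfiable instances from those in which at most a fraction $\delta=2^{-c_0t}$ of the edges can be satisfied. This holds with $7^t$ left labels, $q=2^t$, and degrees at most $5^t$~\cite{Raz98,Fei98}.

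Let $C_1,\dots,C_q$ be the exterior multiplications by the coordinate vectors on the $2^q$-dimensional exterior algebra of $\R^q$. They satisfy $C_jC_k+C_kC_j=0$, and $C_jC_k^\top+C_k^\top C_j$ is $I$ if $j=k$ and $0$ otherwise. Introduce a variable $\theta_{u,a}$ for every vertex $u$ on either side and each of its labels $a$. Let $A(\theta)$ be block diagonal, with the block
\[
B_{uv}=\sum_a\theta_{u,a}C_{\pi_{uv}(a)}+\sum_{k=1}^q\theta_{v,k}C_k^\top
\]
for each edge. Then $d=2^q|\mathcal E|$, and the matrix of each variable has rank at most $5^t2^q\le2^{4q}$. Moreover, $B_{uv}^2=f_{uv}I$ with $f_{uv}=\sum_a\theta_{u,a}\theta_{v,\pi_{uv}(a)}$. For a probability vector $\theta$, it follows that
\[
|\det A(\theta)|=\Big(\prod_{uv\in\mathcal E}f_{uv}\Big)^{2^{q-1}}.
\]

Put $\theta_u=\sum_a\theta_{u,a}$. Let $K$ be the maximum of $\prod_{uv}\theta_u\theta_v$, which is attained at $\theta_u=\deg(u)/(2|\mathcal E|)$. A satisfying labeling achieves $\prod f_{uv}=K$. For any $\theta$ with nonzero determinant, $f_{uv}/(\theta_u\theta_v)$ is the probability that $uv$ is satisfied when labels are drawn independently in proportion to $\theta$. So in the negative case, the AM--GM inequality gives $\prod f_{uv}\le\delta^{|\mathcal E|}K$. The two cases differ by a factor of at least $\delta^{-d/2}$ in the determinant. Taking $t=\lfloor\log_2\log_2\rho\rfloor-2$ keeps the ranks at most $\rho$ and proves the theorem.
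\end{proof}

\appendix
\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Corollary~\ref{cor:structure}]
When $2r=d$ the embedding is the identity. So $|c_M|^2=\val(M)$ and $\E_x|Q(g)|^2=Z(x)$. Put $\bar p_i(x)=\E_xp_i$, and recall that $\sum_ix_i\bar p_i(x)\le2r$. If $\val(M)>0$ and $i\in M$, then $A_i\ne0$. Since $w$ has a density, this implies $\bar p_i(x)>0$. Lemma~\ref{lem:certificate} with $y_i=1/\bar p_i(x)$, followed by Jensen's inequality, gives
\begin{equation}\label{eq:spread}
\val(M)\ \le\ (4\pi)^r\,Z(x)\prod_{i\in M}\bar p_i(x)\qquad\text{for every $r$-matching }M .
\end{equation}

For (a), multiply~\eqref{eq:spread} by $y^M$ and sum over $M$. This gives $Z(y)\le(4\pi)^rZ(x)\langle y,\bar p(x)\rangle^r/r!$ for every $y\in\R^E_{>0}$. Hence the concave function
\[
H(y)=\inf_{x>0}\ \frac{4\pi e}{r}\,Z(x)^{1/r}\,\langle y,\bar p(x)\rangle
\]
is at least $Z(y)^{1/r}$. The choice $x=y$ shows that it is at most $8\pi e\,Z(y)^{1/r}$.

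For (b), take logarithms in~\eqref{eq:spread} at $x=\one$ and average over $\nu$. Since $\sum_i\alpha_i=r$, concavity of the logarithm gives $\sum_i\alpha_i\log(\bar p_i/\alpha_i)\le r\log2$. Therefore
\[
\E_\nu\log\val(M)\le r\log(8\pi)+\log Z(\one)+\sum_i\alpha_i\log\alpha_i.\qedhere
\]
\end{proof}

\univariate*
\begin{proof}
By rescaling, assume that $\xi=1$. We may also assume that $q_j\ne0$. Write $\|X\|_{-t}=(\E|X|^{-t})^{-1/t}$, and put $t=s\rho=1/(2\rho)$. Factor $q(g)=q_D\prod_{k=1}^D(g-\zeta_k)$ with $|\zeta_1|\le\dots\le|\zeta_D|$. Since $D\le\rho$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|q(g)\|_{-s}\ \ge\ |q_D|\prod_{k=1}^D\|g-\zeta_k\|_{-t}.
\end{equation}
We use two bounds on the factors. The first is $\|g-\zeta\|_{-t}\ge\|g-\zeta\|_{-1}\ge\pi^{-1/2}$, from Fact~\ref{fact:gauss}(b). The second is $\|g-\zeta\|_{-t}\ge e^{-2t}|\zeta|$.

To prove the second, expand $(1-\omega)^{-t/2}=1+\sum_{k\ge1}\gamma_k\omega^k$ for $|\omega|<1$. Since $t\le1/2$,
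\[
\gamma_k=\frac t{2k}\prod_{l=1}^{k-1}\Big(1+\frac t{2l}\Big)\le\frac t{2k}(ek)^{1/4},
\qquad\text{so}\qquad\sum_{k\ge1}\gamma_k^2\le2t^2 .
\]
By Parseval's identity, the average of $|1-\omega|^{-t}$ over any centered circle of radius less than one is at most $1+2t^2$. The same holds for radii greater than one, because there $|1-\omega|\ge|1-1/\omega|$. For $\zeta\neq0$, rotation invariance of $g$ now gives $\E|1-g/\zeta|^{-t}\le e^{2t^2}$, as required.

In~\eqref{eq:holder}, use the first bound for $k\le j$ and the second for $k>j$. Vieta's formulas give $|q_j|\le\binom Dj|q_D|\prod_{k>j}|\zeta_k|$. Hence
\[
\|q(g)\|_{-s}\ \ge\ \pi^{-j/2}e^{-2t\rho}\rho^{-j}|q_j|\ \ge\ (5\rho)^{-j}|q_j|,
\]
where we used $2t\rho=1$, $j\ge1$ and $e\sqrt\pi<5$.
\end{proof}

\section{Finite Precision}\label{app:bits}

We replace each continuous sample by a rational one and then compute exactly. No condition number enters the argument.

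\begin{lemma}\label{lem:bits}
Let $f$ be a function on $\R^N$ whose value is determined by the signs of $K$ real polynomials of degree at most $D$. Let $X$ and $X'$ be random vectors with independent coordinates, such that $|\Pr[X_k\in I]-\Pr[X'_k\in I]|\le\delta$ for every $k$ and every interval $I$. Then the laws of $f(X)$ and $f(X')$ are within total variation distance $N(2KD+1)\delta$.
\end{lemma}
\begin{proof}
Replace the coordinates one at a time. With the other coordinates fixed, each polynomial either vanishes identically or has at most $D$ roots. So the line splits into at most $2KD+1$ points and open intervals, on each of which $f$ is constant. The probability of each piece changes by at most $\delta$.
\end{proof}

Below, ``polynomial'' refers to the input length. Given $x^t$, one round of Algorithm~\ref{alg:weights} is a function of polynomially many independent real Gaussians. They are the real and imaginary parts of $g$, of $z$ and of the random entries of the embedding. By Cramer's rule, each $p_i$ is a ratio of real polynomials of polynomial degree in these variables. The next iterate is determined by testing whether $|P(g)|^2=0$ and comparing each $p_i$ with $O(mT4^T)$ thresholds.

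Likewise, implement the choices of Algorithm~\ref{alg:round} with $m$ independent uniform variables in $[0,1]$. Its output is determined by a bounded number of sign conditions of polynomial degree for each possible prefix of $J$.

In both cases Lemma~\ref{lem:bits} applies with $N$, $D$ and $\log K$ polynomial. A uniform variable, or a Gaussian with rational variance, can be approximated to error $\delta$ in the sense of the lemma by a dyadic rational variable. This takes time polynomial in $\log(1/\delta)$ and in the length of the variance, by numerical inversion of the distribution function. Summing the errors over the $T$ rounds and the rounding pass, polynomially many bits make the output distribution exponentially close to the one we analyzed. The same precision suffices for the uniform choice of $t$. Thus each run succeeds with at least half of the stated probability.

All iterates lie on a fixed grid of polynomial bit length. The remaining operations are Gaussian elimination, Pfaffian evaluation and interpolation over $\mathbb{Q}(\sqrt{-1})$, all of which take polynomial time.

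\end{document}
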